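\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}

\newcommand{\ql}{\overline{\mathbb Q}_\ell}
\newcommand{\bF}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\bW}{\mathbb W}
\newcommand{\bX}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fc}{\mathfrak c}
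\newcommand{\fM}{\mathfrak M}
\newcommand{\bw}{\mathbf w}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vp}{\varphi}
\newcommand{\Gh}{\widehat G}
\newcommand{\Th}{\widehat T}
\newcommand{\Bh}{\widehat B}
\newcommand{\Vb}{\overline V}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Hck}{Hck}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cInd}{\operatorname{c-Ind}}

\begin{document}

\title[Reductions of shtuka spaces and the LLC]{Reductions of shtuka spaces and the local Langlands correspondence for unramified tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boyarchenko and Weinstein found affinoids in the Lubin-Tate tower whose reductions realize the local Langlands and Jacquet-Langlands correspondences for primitive characters of an unramified torus. We prove a version of their theorem for every non-singular character of an unramified elliptic torus in any reductive group, and for every cocharacter. The local field and its residue characteristic are arbitrary. In place of affinoids we use models of moduli spaces of shtukas whose reductions are affine Deligne-Lusztig varieties of deep level. The cohomology of the reduction is a direct summand of that of the generic fiber. From this we determine the entire contribution of the character to the cohomology of the generic fiber, with its Weil group action. It is the one predicted by Kottwitz and Fargues. The proof is local.
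\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Fix a nonarchimedean local field $K$, with uniformizer $\varpi$ and residue field $\bF_q$ of characteristic $p$, and a prime $\ell\neq p$. Theorem A of Boyarchenko and Weinstein \cite{BW} provides affinoids around the unramified CM points of the Lubin-Tate tower. The middle cohomology of their reductions realizes the local Langlands and Jacquet-Langlands correspondences for those supercuspidals of $GL_n(K)$ which come from a primitive character of the unramified extension of degree $n$. That theorem concerns one group, one cocharacter and a special class of characters, and it describes the cohomology of the reduction rather than that of the tower. Our aim is to remove these four restrictions.

\medbreak

Let $G$ be a connected reductive group over $K$, and let $T\subset G$ be an elliptic maximal torus which splits over a finite unramified extension $L$. Write $\bX=X_*(T)$, let $W$ be the absolute Weyl group, and let $\sg$ be the Frobenius. Let $\te\colon T(K)\to\ql^\times$ be a smooth character. We take $\te$ to be of finite order, which an unramified twist always achieves. Our one hypothesis is that $\te$ is \emph{non-singular}:
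\[
\te\circ N_{L/K}\circ\al^\vee\ \text{ is nontrivial on $\cO_L^\times$ for every root $\al$.}
\]
For $GL_n$ this says that $\te$ has trivial Galois stabilizer. Up to conjugacy there is a unique embedding ${}^LT\to{}^LG$ which extends $\Th\subset\Gh$, is the identity on the inertia group $I_K\subset\cW_K$, and sends a Frobenius element $\Fr$ into $\Gh_{\rm der}\rtimes\Fr$. Composing it with the parameter of $\te$ gives a discrete parameter $\vp_\te\colon\cW_K\to{}^LG$.

Each $\nu\in\bX$ gives a basic element $\varpi^\nu$, and hence an inner form $G_\nu$ of $G$ containing $T$. In \S\ref{ss:X} we attach to $\te$ a supercuspidal representation $\pi_\nu$ of $G_\nu(K)$, compactly induced from the cohomology of a variety $X_\nu$. We view it as a sheaf on the stack $\Bun_G$ of $G$-bundles on the Fargues-Fontaine curve, extended by zero from the stratum of $\varpi^\nu$. This sheaf depends only on the class of $\nu$ in the group of coinvariants $\bX_\sg$.

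For an algebraic representation $V$ of ${}^LG$, let $T_V$ be the Hecke operator of \cite{FS}, for a fixed choice of $\sqrt q$. The stalks of $T_V\pi_\nu$ are the $\pi_\nu$-parts of the compactly supported intersection cohomology of the moduli spaces of local shtukas attached to $V$ \cite[\S IX.3]{FS}. We fix signs so that $T_\la\pi_\nu=\pi_{\nu+\la}\boxtimes(\la\circ\vp_\te)$ when $G=T$; see \cite[Prop.~IX.6.5]{FS}. For $\chi\in\bX_\sg$ let $V[\chi]$ be the sum of the $\Th$-weight spaces of $V$ whose weights lie in $\chi$. The group $\cW_K$ acts on it through $\vp_\te$.

For $\la\in\bX$, let $V_\la$ be the irreducible representation of $\Gh$ of extremal weight $\la$, and put $d_\la=\frac12\sum_\al|\langle\al,\la\rangle|$. Consider the space of local shtukas of type $\la$ for the basic element $\varpi^\la$, and the fiber bundle over it with fiber $X_0$ which is associated to the level structure. We construct a model of this bundle in which the leg specializes to $\varpi=0$. Its reduction $\Vb_\la$ is a perfect scheme over $\overline\bF_q$, with an action of $G_\la(K)$ and a rank one local system $\cL$ made from $\te$. Put $d=\dim X_0$.

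\begin{thma}
Let $\te$ be non-singular and let $\nu\in\bX$.
\begin{enumerate}[$($a$)$]
\item Every irreducible summand of $\pi_\nu$ has Fargues-Scholze parameter $\vp_\te$.
\item For every algebraic representation $V$ of ${}^LG$ there is a $\cW_K$-equivariant isomorphism
\[
T_V\pi_\nu\;\cong\;\bigoplus_{\chi\in\bX_\sg}\pi_{\nu+\chi}\boxtimes V[\chi]
\]
in $D_{\rm lis}(\Bun_G,\ql)$. In particular the left side lies in the middle degree and vanishes on the non-basic strata.
\item For every $\la\in\bX$, the specialization map
\[
c_\la\colon H^{d+d_\la}_c(\Vb_\la,\cL)\longrightarrow T_{V_\la}\pi_0
\]
is the inclusion of a direct summand. If $\mu$ is minuscule, then the sum of the $c_\la$ for $\la\in W\mu$ is an isomorphism onto $T_{V_\mu}\pi_0$.
\end{enumerate}
\end{thma}

Take $G=GL_n$ and let $V$ be the standard representation. All its weights lie in one class $\chi$, and (b) reads $T_V\pi_0=\pi_\chi\boxtimes\Ind_{L/K}(\te\epsilon)$. Here $\pi_\chi$ is a representation of the division algebra, and $\epsilon$ is unramified with $\epsilon(\varpi)=(-1)^{n-1}$. This is the formula of \cite{BW}, now for the tower itself and for all regular $\te$. In general, (b) gives $T_V\cF\cong\cF\boxtimes(V\circ\vp_\te)$ for $\cF=\bigoplus_{\nu\in\bX_\sg}\pi_\nu$, which is the eigensheaf relation of Fargues' conjecture. When the $\pi_\nu$ are irreducible, (b) is the formula of the Kottwitz conjecture for the packet $\{\pi_\nu\}$. The theorem applies, for instance, to $E_8$ over $\mathbb Q_2$ or $\bF_2(\!(t)\!)$.

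The cohomology of the reductions is described by the next result.

\begin{thmb}
Let $\te$ be non-singular.
\begin{enumerate}[$($a$)$]
\item $H^i_c(X_\nu,\cL)$ is nonzero exactly for $i=\dim X_\nu$. The representation $\pi_\nu$ is a finite direct sum of irreducible supercuspidals. It is irreducible if $\te|_{T(\cO_K)}$ has trivial stabilizer in $N_{G_\nu}(T)(K)/T(K)$.
\item $H^i_c(\Vb_\la,\cL)$ is isomorphic to $\pi_\la$ for $i=d+d_\la$, and vanishes for all other $i$.
\end{enumerate}
\end{thmb}

The affinoids of \cite{BW} have analogues at ramified CM points of the Lubin-Tate tower \cite{IT,Tok,Oni}, and Mieda \cite{Mie} gave a criterion for the cohomology of a reduction to inject into that of the tower. The closest geometric result for other groups is due to Takaya \cite{Tak2}. For $p$-adic $K$, a minuscule cocharacter and suitably generic data on an unramified twisted Levi subgroup, he constructs affinoids and shows that the expected representation occurs in the middle cohomology, tensored with some character of the Weil group of a splitting field. Hansen, Kaletha and Weinstein \cite{HKW} proved a form of the Kottwitz conjecture for $p$-adic $K$ in the Grothendieck group, without the Weil action. Results with the Weil action rest on global methods for $GL_n$ and certain classical groups; see \cite{HT,ALB,BHN}. Cotner and Feng \cite{CF} computed the Fargues-Scholze parameters of Yu's supercuspidals on inertia, and Fu \cite{Fu} treated regular supercuspidals of depth zero. Theorem A(a) overlaps with these results where Yu's construction applies.

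The varieties $X_\nu$ are variants of those of Nie \cite{Nie}, Takaya \cite{Tak1} and Liu, Nie and Yu \cite{LNY}. These papers also relate the resulting representations to those of Yu and Kaletha. The irreducibility in Theorem B(a) is proved in \cite{LNY} for the alternating sum of the cohomology, under a condition on $\te$ which can fail for small $p$. We give a proof that does not need this condition.

\medbreak

Theorem A falls short of the Kottwitz conjecture for all supercuspidal parameters. It does not treat ramified tori, and when $\pi_\nu$ is reducible it does not separate the summands. Also, the generic fibers of our models are not affinoid.

\section{Outline of the paper}

Part 1 constructs the models. In \S\ref{s:groups} we attach to $\te$ a group $J_y$ for each point $y$ of the apartment of $T$. These are Roche's types \cite{Roc} for the split group $G_L$. In \S\ref{s:shtukas} we consider shtukas of level $J_y$ with one leg at $\varpi=0$ and up to two further legs which may move into it. Without the moving legs, the resulting sheaves on $\Bun_G$ are of the kind studied in \cite{GHILZ}.

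Part 2 proves Theorem B. The basic fact is that the intertwining kernels between the groups $J_y$ compose without error terms (\S\ref{s:kernels}). The reduction method of Deligne and Lusztig then computes the cohomology of every special fiber (\S\ref{s:B}).

Part 3 passes to the generic fiber. Theorem C in \S\ref{s:C} says that the maps $c_\la$ multiply like extremal weight vectors, and that $c_\la$ pairs nontrivially with $c_{-\la}$. Both relations come from letting two legs degenerate in two different ways, so we never have to compute nearby cycles. In \S\ref{s:A} we show that these relations imply Theorem A, including its assertion about the non-extremal weights. Moving a leg into a point with level structure is an idea of Gaitsgory \cite{Gai}. The use of Pl\"ucker relations is modeled on Arkhipov and Bezrukavnikov \cite{AB}, and the use of a second leg to split a specialization map is modeled on Xue \cite{Xue}.

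\part{Models of moduli spaces of shtukas}

\section{The level groups}\label{s:groups}

\subsection{Notation}
Let $k=\overline\bF_q$, let $\breve K$ be the completed maximal unramified extension of $K$, and let $v$ be the valuation with $v(\varpi)=1$. For a perfect $k$-algebra $R$ we write $\bW(R)$ for the ring of $\cO_K$-Witt vectors, which is $R[\![\varpi]\!]$ in equal characteristic. Schemes over $k$ are perfect, $LG$ is the loop group, and $T_0$ is the positive loop group of $T$. Tate twists over $k$ are ignored. Put $\Gamma=\bX^\sg$. Since $T$ is elliptic, $\varpi^\Gamma$ is central in $G$, and $T(K)=T(\cO_K)\times\varpi^\Gamma$.

The Lang isogeny and $\te$ define a multiplicative local system $\cL$ on $T_0$ with $\sg^*\cL\cong\cL$. Let $\Omega\subset W$ be its stabilizer, and let $\widetilde W_\te$ be the preimage of $\Omega$ in $N_G(T)(\breve K)/T(\cO_{\breve K})$. For a root $\al$, let $r_\al\geq0$ be the least integer such that $\te\circ N_{L/K}\circ\al^\vee$ is trivial on $1+\fp_L^{r_\al+1}$. If $r_\al>0$, then $\al^{\vee*}\cL$ restricts to a nontrivial Artin-Schreier sheaf on $(1+\fp^{r_\al})/(1+\fp^{r_\al+1})$. If $r_\al=0$, it is a Kummer sheaf, which is nontrivial because $\te$ is non-singular.

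Let $\cA$ be the apartment of $T$ in the reduced building over $\breve K$. For an affine root $a$ with gradient $\al$ we have the root subgroup $U_a=x_a(\cO_{\breve K})$. Put
\[
\varepsilon_a=a-r_\al/2,\qquad a^\dagger=r_\al-a,
\]
so that $\varepsilon_{a^\dagger}=-\varepsilon_a$. With suitable parametrizations, a computation in $SL_2$ gives
\begin{equation}\label{e:sl2}
x_a(u)x_{a^\dagger}(u')=x_{a^\dagger}(u'/t)\,\al^\vee(t)\,x_a(u/t),\qquad t=1+\varpi^{r_\al}uu'.
\end{equation}

\subsection{The groups $J_y$}
The following inequality is the reason why no condition on $p$ is needed. Compare \cite[\S3.1]{LNY}.

\begin{lem}\label{l:comm}
Let $a,b$ be affine roots with nonproportional gradients $\al,\beta$. Then $[U_a,U_b]$ lies in a product of groups $U_{a'}$, where $a'$ has gradient $i\al+j\beta$ with $i,j\geq1$ and
\[
\varepsilon_{a'}\geq i\varepsilon_a+j\varepsilon_b+\tfrac12\min(r_\al,r_\beta).
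\]
\end{lem}

\begin{proof}
Let $c\in\mathbb Z$ be the coefficient of $\gamma=i\al+j\beta$ in Chevalley's commutator formula. We may assume that $c\neq0$ in $K$, and then $a'=ia+jb+v(c)$. We must show that $r_\gamma\leq m+2v(c)$, where $m=\max(r_\al,r_\beta)$.

We have $\gamma^\vee\in\mathbb Z\al^\vee+\mathbb Z\beta^\vee$, unless $\al$ and $\beta$ are short and $\gamma$ is long. In that case $|c|$ is the ratio of the squared lengths. So always $c\gamma^\vee\in\mathbb Z\al^\vee+\mathbb Z\beta^\vee$. Hence $\te\circ N_{L/K}\circ\gamma^\vee$ kills the $c$th powers of elements of $1+\fp_L^{m+1}$. By Hensel's lemma these include $1+\fp_L^{m+2v(c)+1}$.
\end{proof}

For $y\in\cA$, Lemma \ref{l:comm} shows that the groups $U_a$ with $\varepsilon_a(y)\geq0$ are given by a quasi-concave function. By \cite[\S4.6]{BT2} there is a smooth affine model $\cG_y$ of $G$ over $\cO_{\breve K}$, with connected fibers, whose positive loop group $J_y$ is generated by $T_0$ and these $U_a$. It is defined over $\cO_L$, and $\sg(J_y)=J_{\sg y}$.

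We call the hyperplanes $\varepsilon_a=0$ \emph{walls}, and we call $y$ \emph{generic} if it lies on no wall. Let $y$ be generic, and let $U,U^-$ be the unipotent radicals of opposite Borel subgroups containing $T$. Then the big cell of $\cG_y$ contains its special fiber, and
\[
J_y=U_y\times T_0\times U^-_y,\qquad U_y=LU\cap J_y,\quad U_y^-=LU^-\cap J_y.
\]
We write $\cL$ also for the pullback of $\cL$ to $J_y$ along the middle projection.

This local system is multiplicative and independent of $U$. Indeed, let $L'/L$ be finite and unramified. The subgroup generated by the $L'$-points of the $U_a\subset J_y$ meets $T(L')$ in the group generated by the $\al^\vee(1+\fp_{L'}^{r_\al+1})$, by \cite[6.4.9]{BT1}. So the trace function of $\cL$ over each residue extension is a character which is trivial on the root groups, and the claim follows from Chebotarev's theorem.

For generic $y,z$ let $d(y,z)$ be the number of walls separating them. We write $y\geq_Uz$ if $U_y\supset U_z$ and $U^-_y\subset U^-_z$. This holds for at least one $U$, and then
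\begin{equation}\label{e:cell}
J_yJ_z/J_z=U_y/U_z\cong\bA^{d(y,z)}.
\end{equation}
If $\la$ is dominant for $U$, then $y\geq_U\varpi^\la y$ and $d(y,\varpi^\la y)=d_\la$.

\subsection{The variety $X_\nu$ and the representation $\pi_\nu$}\label{ss:X}
Let $\sg_\nu=\operatorname{Ad}(\varpi^\nu)\circ\sg$ be the Frobenius of $G_\nu$. It has a unique fixed point $o_\nu\in\cA$. Put $P_\nu=J_{o_\nu}$, and write $P_\nu(\bF_q)\subset G_\nu(K)$ for its group of $\sg_\nu$-fixed points. Choose a generic $y$ close to $o_\nu$, so that $J_y$ and $J_{\sg_\nu y}$ lie in $P_\nu$. Define
\[
X_\nu=\{g\in P_\nu/J_y\mid g^{-1}\sg_\nu(g)\in J_yJ_{\sg_\nu y}\}.
\]
By Lang's theorem this is the perfection of a smooth variety of pure dimension $d(y,\sg_\nu y)$. The sheaf $\cL\boxtimes\cL$ descends to $J_yJ_{\sg_\nu y}$, and its pullback by the Lang map descends to a local system $\cL$ on $X_\nu$. Put
\[
\kappa_\nu=H_c^{\dim X_\nu}(X_\nu,\cL),\qquad
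\pi_\nu=\cInd_{P_\nu(\bF_q)\varpi^\Gamma}^{G_\nu(K)}\kappa_\nu,
\]
where $\varpi^\Gamma$ acts through $\te$. We normalize $\cL$ so that $\pi_\nu=\te$ when $G=T$. Conjugation by $\varpi^{\bX}$ identifies these data for all $\nu$ in one class of $\bX_\sg$. Independence of $y$ will follow from Proposition \ref{p:special}.

\section{Shtukas with degenerating legs}\label{s:shtukas}

\subsection{Steps}
Let $C$ be the tilt of a completed algebraic closure of $K$. Put $Z=\Spd\cO_C$, with open point $\eta=\Spd C$ and closed point $0=\Spd k$. Products are taken over $k$. Let $\xi\in\bW(\cO_C)$ generate the ideal defining the untilt, normalized to have image $\varpi$ in $\bW(k)$. Let $\zeta\in\cO_C$ be its reduction modulo $\varpi$.

For $S=\Spa(R,R^+)$ perfectoid over $k$, let $\cY_S\subset\Spa\bW(R^+)$ be the locus where the Teichm\"uller lift of a pseudouniformizer is nonzero. A map $S\to Z$ gives a divisor $\xi=0$ on $\cY_S$, called the leg. It equals the divisor $\varpi=0$ where $\zeta=0$, and is disjoint from it where $\zeta\neq0$. Let $B^+$ be the completion of the structure sheaf along $\varpi\xi=0$, or along $\varpi=0$ if there is no leg.

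We use two kinds of \emph{steps} $s$ between generic points of $\cA$. Each has a double coset $Q_s$, formed as a v-sheaf, and a length $d(s)$.
\begin{itemize}
\item The \emph{fixed step} $(y,\nu,z)$ goes from $y$ to $z$. It has $Q_s=\cG_y(B^+)\varpi^\nu\cG_z(B^+)$ and length $d(y,\varpi^\nu z)$.
\item The \emph{moving step} $D_\la$ goes from $y$ to $y$ and lives over $Z$. It has $Q_s=\cG_y(B^+)\xi^\la\cG_y(B^+)$ and length $d_\la$. Over $0$ it is the fixed step $(y,\la,y)$.
\end{itemize}
Pull $\cL$ back along $\cG_y(B^+)\to\cG_y(\bW(R))=J_y(R)$. The stabilizer of the base point $\varpi^\nu$ or $\xi^\la$ of $Q_s$ has connected geometric fibers, and its two projections to $T_0$ agree, as one checks on geometric points. So $\cL\boxtimes\cL$ descends to a local system $\cL$ on $Q_s$. It is determined by its equivariance and by its trivialization along the base point. We write $Q_s*Q_{s'}$ for the contracted product.

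\begin{lem}\label{l:local}
Let $\la$ and $\mu$ be dominant for $U$.
\begin{enumerate}[$($a$)$]
\item The map $Q_{D_\la}/\cG_y(B^+)\to Z$ is representable in locally spatial diamonds, partially proper, and cohomologically smooth of dimension $d_\la$.
\item $Q_{D_{\la+\mu}}$ is an open subsheaf of $Q_{D_\la}*Q_{D_\mu}$ which contains the fiber over $0$.
\item If $s=(y,\nu,z)$ and $y\geq_U\varpi^\nu z$, then $Q_s*Q_{D_\la}\cong Q_{D_\la}*Q_s$, compatibly with the multiplication maps.
\end{enumerate}
The identifications in (b) and (c) respect $\cL$.
\end{lem}

\begin{proof}
Over $\eta$ we have $B^+=\bW(R)\times B^+_{\rm dR}$. There (a) and (b) are standard facts about open Schubert cells \cite[Prop.~VI.2.4]{FS}, and (c) holds because the two steps take place at disjoint divisors.

A section of $\cG_y(B^+)$ over $S$ lies in the big cell over an open neighborhood of the locus $\zeta=0$. Near that locus, therefore, every section of $Q_{D_\la}$ lies in $U_y(B^+)\xi^\la\cG_y(B^+)$. This subsheaf is open over $\eta$, so it is open. Its quotient by $\cG_y(B^+)$ is $U_y(B^+)/\xi^\la U_y(B^+)\xi^{-\la}$, which is an iterated $\bA^1$-bundle of dimension $d_\la$. This proves (a).

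In the same way, near $\zeta=0$ the multiplication map identifies the contracted product in (b) with $U_y(B^+)\xi^{\la+\mu}\cG_y(B^+)$. It identifies both products in (c) with $U_y(B^+)\xi^\la\varpi^\nu\cG_z(B^+)$. The local systems agree because they are equivariant and agree at the base points.
\end{proof}

\subsection{Words and shtukas}\label{ss:words}
A \emph{word} $\bw=s_1\cdots s_n$ is a sequence of steps, with $s_i$ going from $y_{i-1}$ to $y_i$ and $y_n=\sg y_0$. Its length is $d(\bw)=\sum d(s_i)$. It will have $r\leq2$ moving steps, each with its own leg.

Let $\Sht(\bw)$ be the v-stack over $Z^r$ which classifies the following data:
\begin{itemize}
\item $\cG_{y_i}$-torsors $\cP_i$ on $\cY_S$ for $0\leq i\leq n$, with $\cP_n=\sg^*\cP_0$;
\item modifications $\cP_i\dashrightarrow\cP_{i-1}$ of relative position $Q_{s_i}$, supported at $\varpi=0$ if $s_i$ is fixed and at its leg if $s_i$ is moving;
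\item a $\Gamma$-torsor on $S$.
\end{itemize}
Far from $\varpi=0$ the torsor $\cP_0$ is $\sg$-equivariant, so it gives a $G$-bundle on the Fargues-Fontaine curve. Twisting this bundle by the $\varpi^\Gamma$-torsor, we get a map
\[
f_\bw\colon\Sht(\bw)\to\Bun_G\times Z^r.
\]

After trivializing the $\cP_i$ along the divisors, compatibly with $\cP_n=\sg^*\cP_0$ along $\varpi=0$, we can pull back the local systems on the $Q_{s_i}$. Their tensor product descends to $\Sht(\bw)$, because $\cL$ is multiplicative and $\sg$-invariant. We tensor it with the local system given by $\te|_{\varpi^\Gamma}$ and call the result $\cL$.

Suppose that all the steps are fixed, say $s_i=(y_{i-1},\nu_i,y_i)$, and put $\nu=\sum\nu_i$. The same moduli problem over perfect $k$-algebras, with a framing by $\varpi^\nu$, is the affine Deligne-Lusztig variety
\[
\Vb(\bw)=\Bigl\{(g_i)\in\prod_{i=0}^nLG/J_{y_i}\Bigm| g_{i-1}^{-1}g_i\in J_{y_{i-1}}\varpi^{\nu_i}J_{y_i},\ g_n=\varpi^\nu\sg(g_0)\Bigr\}\Big/\varpi^\Gamma.
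\]
It is locally of perfectly finite type by \cite{HV}, and it carries a local system $\cL$ defined as above.

From now on we fix a generic $y$ close to $o_0$ and put $F_\nu=(y,\nu,\sg y)$. The model mentioned in the introduction is the fiber of $\Sht(F_0D_\la)$ over the point $\varpi^\la$ of $\Bun_G$. Its reduction is $\Vb_\la=\Vb\bigl(F_0\cdot(\sg y,\la,\sg y)\bigr)$.

\subsection{Two operations}
Dropping $\cP_0$ and appending $\sg^*\cP_1$ gives the \emph{rotation} isomorphism
\begin{equation}\label{e:rot}
\Sht(s_1s_2\cdots s_n)\cong\Sht\bigl(s_2\cdots s_n\,\sg(s_1)\bigr).
\end{equation}
It respects $\cL$ and the maps to $\Bun_G$. If $s_1=D_\la$, then $\sg(s_1)$ is $D_{\sg\la}$, formed with $\sg(\xi)$ in place of $\xi$.

Let $\Hck^\la$ be the Hecke stack over $\eta$ of modifications of $G$-bundles of type exactly $\la$.

\begin{lem}\label{l:remove}
Consider a word $\bw D_\la$. Over the locus where the last leg has $\zeta\neq0$ and any other leg has $|\zeta'|\leq|\zeta|$, we have
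\[
\Sht(\bw D_\la)\cong\Hck^\la\times_{\Bun_G}\Sht(\bw).
\]
The sheaf $\cL$ on the left is the pullback of $\cL$ from $\Sht(\bw)$, tensored with the inverse of the line $(\xi^\la)^*\cL$ on $\eta$.
\end{lem}

\begin{proof}
The divisors $\sg^{-j}(\xi)=0$ with $j\geq1$ meet no leg. Near the $j$th of them, the Frobenius structure identifies all the $\cP_i$ with $\sg^{-j*}\cP_n$. For each $i<n$ and each $j\geq1$, replace $\cP_i$ there by its modification $\sg^{-j*}\cP_{n-1}$. The new torsors satisfy $\sg^*\cP'_0=\cP'_{n-1}$, so they form a point of $\Sht(\bw)$. The two associated $G$-bundles differ by a modification of type $\la$, and the construction is reversible. Nothing changes along $\varpi=0$. There $\xi^\la$ is a point of $T_0$, which accounts for the line.
\end{proof}

\subsection{Representability}
For one leg and parahoric level, the next result is due to Gleason \cite{Gle}. The chart used in our proof is a variant of his.

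\begin{prop}\label{p:rep}
The map $f_\bw$ is partially proper, representable in locally spatial diamonds, and locally of finite $\operatorname{dim.trg}$. This remains true if the double coset of a fixed step is replaced by a bounded closed union of double cosets.
\end{prop}

\begin{proof}
We may omit the $\Gamma$-torsor. Indeed, $\Gamma$ then acts freely and discontinuously on the fibers, because each character of $G$ gives a framed shtuka of rank one, and these form a torsor under $K^\times/\cO_K^\times$.

Let $Y$ be the fiber of $f_\bw$ over a strictly totally disconnected $S$. We may replace $S$ by a pro-\'etale cover \cite[\S13]{Sch}. Given a meromorphic function on $\{\varpi\neq0\}\subset\cY_S$, the locus in $S$ where it extends to $\cY_S$ is closed: its polar parts must vanish, and near $\varpi=0$ it must be bounded by its maximum on a fixed circle. So $Y$ is a separated v-sheaf. It is partially proper because the moduli problem does not depend on $R^+$.

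\emph{Step 1.} Let $f$ be a product of powers of $\varpi$ and of equations of legs. Let $\fM$ classify rank $m$ bundles $\cV$ on $\cY$, with a map $\tau\colon\sg^*\cV\dashrightarrow\cV$ such that $f\tau^{\pm1}$ have no poles, and with a trivialization of the associated bundle on the curve. We claim that $\fM$ is a locally spatial v-sheaf over $S$.

Let $\widetilde\fM$ classify matrices $\tau$ with $f\tau^{\pm1}\in M_m(\bW(R^\circ))$, together with such a trivialization. The matrices form an affinoid perfectoid space. The trivializations form a $GL_m(K)$-torsor over an open subset of it \cite[Thm.~III.2.4]{FS}. So $\widetilde\fM$ is locally spatial.

The map $\widetilde\fM\to\fM$ is surjective. The trivialization extends $\cV$ to the analytic locus of $\Spa\bW(R^\circ)$, and vector bundles of constant rank on that locus are free when the base is a product of points (\cite[\S4]{Gut}; see also \cite{GIZ}).

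The map is a torsor under $GL_m(\bW(R^\circ))$. To see this, suppose that $g=\sum[a_i]\varpi^i$ is a matrix on $\cY$ with $\sg(g)=\tau^{-1}g\tau'$. At a rank one point of the base, with valuation $\operatorname{val}$, put $v_s(g)=\min_i(i+s\operatorname{val}a_i)$. There is a constant $c$ with $v_{qs}(g)\geq v_s(g)-c$ for all large $s$. So $v_s(g)\geq-O(\log s)$, which forces $\operatorname{val}a_i\geq0$ for all $i$.

Hence $\widetilde\fM\to\fM$ is quasicompact, open and surjective. As $\fM$ is separated, the claim follows.

\emph{Step 2.} Choose a faithful representation of $G$ over $K$ and a lattice over $\cO_{\breve K}$ such that $\cG_{y_0}\to GL_m$ is a closed immersion with quasi-affine quotient. For this, apply \cite[Prop.~1.3]{PR} over $\cO_L$ and restrict scalars. By \cite[Prop.~III.3.1]{FS} we may assume that the resulting vector bundle on the curve over $S$ is a modification of the trivial one. Insert this modification as one more leg, outside all the others, as in Lemma \ref{l:remove}. This gives a map $Y\to\fM$.

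To recover $Y$ from $\fM$, one first imposes a closed condition at the new leg. One then imposes the locally closed condition that the $G$-structure, which is given far from $\varpi=0$, extends to a $\cG_{y_0}$-structure. Finally one chooses the intermediate torsors in the spaces of \eqref{e:cell} and Lemma \ref{l:local}(a). Thus $Y$ is a locally spatial v-sheaf.

\emph{Step 3.} By \cite[Thm.~12.18]{Sch}, it now suffices to stratify $Y$ into finitely many locally spatial diamonds of finite $\operatorname{dim.trg}$. Stratify $S$ according to which $\zeta_i$ vanish and which $|\zeta_i|$ is larger. Steps at disjoint divisors commute, so Lemma \ref{l:remove} removes the legs with $\zeta_i\neq0$, starting with the outermost. We may therefore assume that all steps are fixed.

Then $\Sht(\bw)$ maps to the stack of meromorphic $G$-bundles of \cite{GIZ}, with fibers locally of finite dimension in a product of the spaces $LG/J_{y_i}$; they are the analytifications of affine Deligne-Lusztig varieties, which are finite dimensional. Only finitely many generic Newton strata occur. By \cite[Thm.~1.1]{GIZ} these strata are the charts $\cM_b$ of Fargues and Scholze, and $\cM_b\to\Bun_G$ is representable in locally spatial diamonds \cite[Thm.~V.3.7]{FS}. Its fibers classify filtrations of a fixed type, so they are built from Banach-Colmez spaces of bounded dimension.
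\end{proof}

\subsection{Coefficients}\label{ss:coeff}
Let $\Lambda$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ containing $\sqrt q$ and the values of $\te$. On v-stacks we use the $\ell$-adically complete \'etale categories of \cite[\S26]{Sch} with coefficients in $\Lambda$, and we invert $\ell$ on morphisms. By Proposition \ref{p:rep} we may define
\[
\cH(\bw)=Rf_{\bw!}\cL\,[d(\bw)]
\]
on $\Bun_G\times Z^r$. Its formation commutes with base change.

Call an object of $D_{\rm lis}(\Bun_G,\Lambda)$ \emph{admissible} if on each stratum its invariants under open pro-$p$ subgroups are perfect complexes. Hecke operators preserve admissibility \cite[Prop.~VII.7.9, Thm.~IX.2.2]{FS}. Completion does not change these invariants, so it is fully faithful on admissible objects. Hence maps between completed admissible objects, and relations among such maps, pass to $D_{\rm lis}(\Bun_G,\ql)$. Once Theorem B(a) is proved, this lets us write $\pi_\nu$ also for the completion of the induction of a lattice in $\kappa_\nu$.

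\part{Deligne-Lusztig theory for the groups $J_y$}

\section{Intertwining kernels}\label{s:kernels}

In this section $x,y,z$ are arbitrary generic points. Let $\cI_{y,z}$ be the sheaf $\cL[d(y,z)]$ on $J_yJ_z$, extended by zero to $LG$. For $w\in\widetilde W_\te$ with representative $\dot w$, conjugation by $\dot w$ carries $(J_z,\cL)$ to $(J_{wz},\cL)$. Let $\cI(y,w,z)$ be the right translate of $\cI_{y,wz}$ by $\dot w$; it is supported on $J_y\dot wJ_z$. We write $*$ for convolution with compact supports over the middle group.

\begin{prop}\label{p:conv}
\begin{enumerate}[$($a$)$]
\item There is an equivariant isomorphism
\[
\cI(x,w,y)*\cI(y,w',z)\cong\cI(x,ww',z),
\]
unique up to a scalar.
\item $\cI_{y,z}$ is also the $*$-extension of its restriction to $J_yJ_z$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) We may assume that $w=w'=1$. Uniqueness holds because $J_xJ_z$ is connected. If $d(x,z)=d(x,y)+d(y,z)$, the multiplication map is an isomorphism by \eqref{e:cell}. Induction on $d(y,z)$ therefore reduces us to proving that $\cI_{z,y}*\cI_{y,z}\cong\cI_{z,z}$ when $y$ and $z$ are separated by one wall $\varepsilon_a=0$. Say $U_a\subset J_z$. Modulo $J_z$, the multiplication map is
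\[
\bA^2\to LG/J_z,\qquad(u,u')\mapsto x_a([u])x_{a^\dagger}([u'])J_z.
\]
We read off its fibers from \eqref{e:sl2}. The fiber over the base point is the line $u'=0$, with the constant sheaf. If $r_\al>0$, any other fiber is a line on which $u'\neq0$ is constant, with a nontrivial Artin-Schreier sheaf. If $r_\al=0$, any other fiber is a copy of $\mathbb G_m$ with coordinate $t$, with a nontrivial Kummer sheaf. (The points other than the base point form one $J_z$-orbit in $\mathbb P^1$, so it is enough to check one of them.) These other fibers have no cohomology.

(b) Let $y$ and $z$ be separated by one wall, and let $x_0$ be a general point of their common face. The spaces $LG/J_y$ and $LG/J_z$ are bundles over $LG/J_{x_0}$. If $r_\al>0$ their fibers are affine lines, and by \eqref{e:sl2} convolution with $\cI_{y,z}$ is locally the Fourier transform along the fibers. Its $!$- and $*$-versions agree \cite[\S2]{KL}. If $r_\al=0$ the fibers are projective lines, and the kernel has nontrivial monodromy around the missing point, so the two versions agree again. Now write a general $\cI_{y,z}$ as a convolution of $d(y,z)$ such kernels.
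\end{proof}

Call $t\in G(\breve K)$ \emph{relevant} if $\cL$ and its conjugate by $t$ agree on the identity component of $J_y\cap tJ_yt^{-1}$.

\begin{prop}\label{p:support}
Every relevant element lies in $J_y\dot wJ_y$ for some $w\in\widetilde W_\te$.
\end{prop}

\begin{proof}
Suppose that $t$ is a counterexample. Pass to points over a sufficiently large unramified extension $L'$ of $L$, and to trace functions. Then $t$ intertwines the character of $J_y$ defined by $\cL$. So there is a nonzero bi-equivariant function $f$ on $G(L')$ which is supported on $J_ytJ_y$.

For $z\geq_Uy$ put $f_z=\cI_{z,y}*f*\cI_{y,z}$. Up to a scalar, this is the average of $f$ over $U_z\times U_z$. It is nonzero by Proposition \ref{p:conv}(a).

We claim that $f_z$ vanishes at each point $\dot w$ of the normalizer of $T$. If $w\notin\widetilde W_\te$, this follows from equivariance under $T_0$. If $w\in\widetilde W_\te$, then $f_z(\dot w)$ is a multiple of the integral of $f$ against $\cI_{y,z}*\cI(z,w,z)*\cI_{z,y}$, formed for $\te^{-1}$. That function is supported on $J_y\dot wJ_y$, where $f$ vanishes.

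We now show, by induction along the closure order, that $f_z$ vanishes on each Bruhat cell $U\dot wTU$ once $U_z$ is large. If $f_z$ vanishes on the boundary of the cell, then its restriction to the cell has compact support. For $U_{z'}$ large enough, the restriction of $f_{z'}$ is then supported on $U_{z'}\dot wTU_{z'}$. It is invariant under $U_{z'}\times U_{z'}$ and vanishes on $\dot wT$, so it is zero. Thus $f_z=0$ for some $z$, a contradiction.
\end{proof}

\section{Proof of Theorem B}\label{s:B}

For part (a) we may replace $G$ by $G_\nu$. So we take $\nu=0$, drop it from the notation, and write $J=J_y$.

\subsection{Concentration in one degree}

\begin{lem}\label{l:clean}
The map $H^i_c(X,\cL)\to H^i(X,\cL)$ is an isomorphism, and both sides vanish for $i\neq d$.
\end{lem}

\begin{proof}
We work in a large finite type quotient of $P$. Let $\cF$ be the sheaf on $P\times P/J$ obtained from $\cI_{y,\sg y}$ by pullback along $(h,g)\mapsto g^{-1}h\sg(g)$. By Lang's theorem its support is $(P\times X)/P(\bF_q)$. By Proposition \ref{p:conv}(b) and smooth base change, its $!$- and $*$-pushforwards to $P$ are locally constant, with stalks $R\Gamma_c(X,\cL)[d]$ and $R\Gamma(X,\cL)[d]$.

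Let $P^+$ be the unipotent radical of $P$, and put $B=JP^+$. Then $P/B$ is the flag variety of $P/P^+$, which is proper. So it suffices to compare the two pushforwards of $\cF$ to $P\times P/B$.

Let $a_1,\dots,a_e$ be the affine roots $a$ with $\varepsilon_a(o)=0$, $\varepsilon_a(y)>0$ and $r_\al>0$. For $u,u'\in\bA^e$ put $j(u)=\prod x_{a_i}([u_i])$ and $b(u')=\prod x_{a_i^\dagger}([u'_i])$. Then $b$ identifies $\bA^e$ with $B/J$. By Lemma \ref{l:comm} and \eqref{e:sl2}, the element $b(u')^{-1}j(u)b(u')$ lies in $J$. The pullback of $\cL$ by it is the Artin-Schreier sheaf of $\sum c_iu_iu'_i$, with all $c_i\neq0$.

Locally on $P/B$ choose a section $g_0$, and write $g=g_0b(u')$ and $h=g_0j(u)h'$, with $h'$ in a local transversal. Then $\cF$ is the tensor product of this Artin-Schreier sheaf with a sheaf that does not depend on $u$. The pushforward along $u'$ is therefore a Fourier transform, and the first assertion follows from \cite[\S2]{KL}.

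The image of $X$ in $P/B$ lies in a classical Deligne-Lusztig variety, and these are quasi-affine \cite{Haa}. As $P/J\to P/B$ is affine, $X$ is quasi-affine. So is a finite \'etale cover $\widetilde X$ which trivializes $\cL$. The map $H^i_c(\widetilde X)\to H^i(\widetilde X)$ factors through the cohomology of an affine variety of dimension $d$, so it is zero for $i>d$. This gives the vanishing for $i>d$. Poincar\'e duality and the same statement for $\te^{-1}$ give it for $i<d$.
\end{proof}

In particular $H^d_c(X,\cL^{-1})$ is dual to $\kappa$.

\subsection{Intertwining}

\begin{lem}\label{l:mackey}
If $\gamma\in G(K)$ intertwines $\kappa$, then $\gamma\in P\dot wP$ for some $w\in\widetilde W_\te^\sg$. Moreover
\[
1\leq\dim\End\kappa\leq\#\{w\in\widetilde W_\te^\sg\mid\dot w\in P\}.
\]
\end{lem}

\begin{proof}
Let $H$ be the quotient of $P\cap\gamma P\gamma^{-1}$ by a deep $\sg$-stable congruence subgroup. Let $\Sigma$ be the variety of triples $(h,g,g')\in H\times P/J\times\gamma P/J$ for which
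\[
\tau=g^{-1}h\sg(g)\quad\text{and}\quad\tau'=g'^{-1}h\sg(g')
\]
lie in $J\sg(J)$. It carries the local system $\cM=\tau^*\cL\otimes\tau'^*\cL^{-1}$. By Lang's theorem, the open and closed part where $h\in H^\circ$ is $(H^\circ\times X\times\gamma X)/H^\circ(\bF_q)$. Its cohomology is
\begin{equation}\label{e:mackey}
R\Gamma_c(H^\circ)\otimes\Hom_{H^\circ(\bF_q)}({}^\gamma\kappa,\kappa)[-2d].
\end{equation}

Now fix $(g,g')$ and put $t=g^{-1}g'$. The fiber of $\Sigma$ over $(g,g')$ consists of the pairs $(\tau,\tau')$ with $t=\tau\sg(t)\tau'^{-1}$, modulo the congruence subgroup. It is a torsor under $\sg(J\cap tJt^{-1})$, modulo the same subgroup. The base of this torsor is the fiber over $t$ of the convolution map for $J\sg(J)$, $\sg(JtJ)$ and $\sg(J)J$.

If $t$ is not relevant, then $\cM$ has no cohomology along the fibers of the torsor. Otherwise $t\in J\dot wJ$ with $w\in\widetilde W_\te$, by Proposition \ref{p:support}. In that case $J\cap tJt^{-1}$ is connected and $\cM$ descends to the base. The cohomology of the base is a shift of the stalk at $t$ of
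\[
\cI_{y,\sg y}*\cI(\sg y,\sg w,\sg y)*\cI_{\sg y,y}\cong\cI(y,\sg w,y).
\]
As $J$ lies in an Iwahori subgroup, this vanishes unless $\sg w=w$. If $\sg w=w$, the cohomology of the base is a line in degree $2d$. Comparison with \eqref{e:mackey} gives the first assertion.

Take $\gamma=1$. Each $P$-orbit of pairs $(g,g')$ which contributes does so in degrees at most $2\dim H+2d$, and contributes at most a line in that degree. The diagonal is a closed orbit. The part of $\Sigma$ over it is irreducible of dimension $\dim H+d$, and $\cM$ is trivial there, so it contributes exactly a line. By \eqref{e:mackey}, the cohomology of $\Sigma$ in degree $2\dim H+2d$ is $\End\kappa$.
\end{proof}

Let $N_\te\subset N_G(T)(K)$ be the preimage of $\widetilde W_\te^\sg$. It surjects onto that group by Lang's theorem. It fixes $o$, so it normalizes $P$. The group $P^\natural=P(\bF_q)N_\te$ contains $P(\bF_q)\varpi^\Gamma$ with finite index, and by Lemma \ref{l:mackey} it contains every element which intertwines $\kappa$. Hence each irreducible summand of the induction of $\kappa$ to $P^\natural$ is intertwined only by $P^\natural$. Such a summand induces to an irreducible supercuspidal representation \cite[Prop.~1.5]{Car}. If $N_\te=T(K)$, then $P^\natural=P(\bF_q)\varpi^\Gamma$ and $\kappa$ is irreducible. This proves Theorem B(a).

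\subsection{The special fibers}
The next result contains Theorem B(b).

\begin{prop}\label{p:special}
\begin{enumerate}[$($a$)$]
\item In any word, replacing consecutive fixed steps $(x,\nu,x')(x',\nu',x'')$ by $(x,\nu+\nu',x'')$ does not change $\cH(\bw)$. The identification is canonical up to a scalar and is compatible with Lemma \ref{l:remove}.
\item If $\bw$ consists of fixed steps with $\sum\nu_i=\nu$, then
\[
\cH(\bw)\cong\pi_\nu\cong R\Gamma_c(\Vb(\bw),\cL)[d(\bw)].
\]
\end{enumerate}
\end{prop}

\begin{proof}
(a) Forget the torsor between the two steps. This maps $\Sht(\bw)$ to the stack in which the composite step is only required to lie in a bounded closed set. Locally this map is a base change of the analytification of the convolution map. Analytification commutes with $!$-pushforward \cite[Prop.~27.4]{Sch}, so the claim follows from Proposition \ref{p:conv}(a).

(b) By (a) we may assume that $\bw=(x,\nu,\sg x)$. For any generic $x'$, part (a) and rotation give identifications
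\[
(x,\nu,\sg x)\sim(x,0,x')(x',\nu,\sg x)\sim(x',\nu,\sg x)(\sg x,0,\sg x')\sim(x',\nu,\sg x').
\]
The same operations apply to $\Vb(\bw)$. So we may assume that $x$ is the point close to $o_\nu$ which was used to define $X_\nu$. By Lang's theorem, $\Vb(\bw)$ is then the disjoint union of the translates of $X_\nu$ indexed by $G_\nu(K)/P_\nu(\bF_q)\varpi^\Gamma$. This gives the second isomorphism.

Pushing out a point of $\Sht(\bw)$ to the group $\cG_{o_\nu}$ gives a shtuka without legs for the Frobenius $\sg_\nu$. This is the same as a $P_\nu(\bF_q)$-torsor \cite[Prop.~22.6.1]{SW}. The original point is recovered from a reduction of structure group, that is, from a point of $X_\nu$. So $\Sht(\bw)=[X_\nu^\diamondsuit/P_\nu(\bF_q)\varpi^\Gamma]$, and $f_\bw$ factors through the open stratum $[*/G_\nu(K)]$ in the evident way. This gives the first isomorphism.
\end{proof}

\part{Realization of the correspondences}

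\section{The specialization maps}\label{s:C}

\subsection{Specialization}
Let $\mathrm{pr}$ denote any projection to $\Bun_G$. Let $Z'\subset Z\times\eta$ be the locus $|\zeta_1|\leq|\zeta_2|$. It contains $0\times\eta$ and the diagonal copy of $\eta$.

\begin{lem}\label{l:sp}
\begin{enumerate}[$($a$)$]
\item Pullback from $\Bun_G$ to $\Bun_G\times\eta$ is an equivalence. Pullback to $\Bun_G\times Z$ and to $\Bun_G\times Z'$ is fully faithful.
\item For $\cH$ on $\Bun_G\times Z$ we have $R\mathrm{pr}_*\cH=\cH|_0$. Every map $\cH|_\eta\to\mathrm{pr}^*A$ extends uniquely over $Z$.
\item For $\cH$ on $\Bun_G\times Z^2$ we have $R\mathrm{pr}_*\cH=\cH|_{(0,0)}$ over each basic stratum.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to treat torsion coefficients. The first assertion of (a) is \cite[Cor.~V.2.3]{FS}. The field $C$ is the completion of a union of fields $k(\!(t_j)\!)$. So $Z'\to\eta$ is a limit of closed perfectoid discs. Over a perfectoid base, $Z$ is an increasing union of such limits. Discs are universally acyclic, and (a) follows.

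For (b), let $j\colon\eta\to Z$ be the inclusion. The first claim holds for $\mathrm{pr}^*A$ by (a), and it holds for sheaves supported at $0$. So it holds for $j_!j^*\mathrm{pr}^*A$. By (a), every $j_!j^*\cH$ has this form, so it holds for all $\cH$. Applying it to $Rj_*j^*\mathrm{pr}^*A$ shows that this sheaf is $\mathrm{pr}^*A$, which gives the second claim.

For (c), take invariants under open pro-$p$ subgroups and push forward along $Z^2\to\Spd k[\![t_1,t_2]\!]$. Both operations are qcqs pushforwards, so they commute with base change \cite[Prop.~17.6]{Sch}. It remains to recall that the cohomology of any complex on $\Spd k[\![t_1,t_2]\!]$ is its stalk at the closed point \cite[Thm.~IV.5.3, Rem.~V.4.3]{FS}.
\end{proof}

Given $a\colon\cH|_\eta\to\mathrm{pr}^*A$, let $\operatorname{sp}(a)\colon\cH|_0\to A$ be the restriction to $0$ of its extension. Equivalently, $\operatorname{sp}(a)$ is the composite $\mathrm{pr}^*(\cH|_0)\to\cH\to\mathrm{pr}^*A$ over $\eta$. It is functorial in $\cH$ and $A$.

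Let $\cJ_\la$ be the constant sheaf on the open Schubert cell of type $\la$, shifted by $d_\la$ and extended by zero. It maps to the Satake sheaf $\cS_\la$, which is the kernel of $T_{V_\la}$. Trivialize the line in Lemma \ref{l:remove}. That lemma then gives a map
\[
a_\la\colon\cH(F_\nu D_\la)|_\eta\to\mathrm{pr}^*T_{V_\la}\cH(F_\nu).
\]
We identify $\cH(F_\nu)$ with $\pi_\nu$. By Proposition \ref{p:special}(a), $\cH(F_\nu D_\la)|_0=\pi_{\nu+\la}$. Define
\[
c_\la=\operatorname{sp}(a_\la)\colon\pi_{\nu+\la}\to T_{V_\la}\pi_\nu.
\]
We leave $\nu$ out of the notation. For $\nu=0$ the source is $H_c^{d+d_\la}(\Vb_\la,\cL)$, by Proposition \ref{p:special}(b), and this is the map in Theorem A(c).

\subsection{The relations}
Write $c_\la c_\mu$ for the composite
\[
T_{V_\mu}(c_\la)\circ c_\mu\colon\pi_{\nu+\la+\mu}\to T_{V_\la\otimes V_\mu}\pi_\nu,
\]
and write $\doteq$ for equality up to a nonzero scalar. Let $\Fr\in\cW_K$ be a Frobenius element which acts on $\bX=X^*(\Th)$ as $\sg$.

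\begin{thmc}
The following hold for every $\nu\in\bX$.
\begin{enumerate}[$($i$)$]
\item $\gamma\circ c_\la=\la(\vp_\te(\gamma))\,c_\la$ for all $\gamma\in I_K$.
\item If $\la$ and $\mu$ lie in a common closed Weyl chamber, then $c_\la c_\mu\doteq c_{\la+\mu}$, where $V_{\la+\mu}$ is embedded in $V_\la\otimes V_\mu$.
\item $\langle c_\la c_{-\la}\rangle\doteq\operatorname{id}_{\pi_\nu}$, where the brackets denote the contraction $V_\la\otimes V_{-\la}\to\ql$.
\item There is a regular $\la$ such that $\Fr\circ\,c_\la=c_{\sg\la}\circ\iota$ for some isomorphism $\iota\colon\pi_{\nu+\la}\to\pi_{\nu+\sg\la}$.
\end{enumerate}
\end{thmc}

\subsection{Proof of (i) and (iv)}
The group $\cW_K$ acts on $Z$ over $k$. Its action on Hecke operators is the one induced by its action on $\eta$, through Lemma \ref{l:sp}(a).

An element of $I_K$ multiplies $\xi$ by a unit $u$ with image $1$ in $\bW(k)$. This does not change $\Sht(F_\nu D_\la)$. It changes $\cL$ by the local system $(u^\la)^*\cL$ on $Z$, which is canonically trivial. So $\cH(F_\nu D_\la)$ is $I_K$-equivariant, with trivial action over $0$. By Lemma \ref{l:remove}, the map $a_\la$ is equivariant up to the character of $I_K$ on the line $(\xi^\la)^*\cL$. Hence $\gamma\circ c_\la$ is a multiple of $c_\la$, by a scalar which depends only on $T$, $\te$, $\la$ and $\gamma$. When $G=T$, the map $c_\la$ is an isomorphism and the scalar is $\la(\vp_\te(\gamma))$. This proves (i).

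For (iv), choose $U$ with $y\geq_U\varpi^\nu\sg y$, and let $\la$ be regular and dominant for $U$. Lemma \ref{l:local}(c) and \eqref{e:rot} give isomorphisms over $\Bun_G\times Z$,
\[
\Sht(F_\nu D_\la)\cong\Sht(D_\la F_\nu)\cong\Sht\bigl(F_\nu\,\sg(D_\la)\bigr),
\]
which respect $\cL$. Up to a unit as above, $\sg(\xi)$ is the translate of $\xi$ by a Frobenius element of $\cW_K$. So the last stack is the Frobenius pullback of $\Sht(F_\nu D_{\sg\la})$. Over $\eta$, the construction of Lemma \ref{l:remove} produces the same point of $\Sht(F_\nu)$ and the same modification of $G$-bundles from both ends. Thus the composite isomorphism covers the map $\Fr\colon T_{V_\la}\pi_\nu\to T_{V_{\sg\la}}\pi_\nu$, up to a scalar. Its restriction to $0$ gives $\iota$.

\subsection{Proof of (ii) and (iii)}
Let $\la,\mu$ be arbitrary, and put $\cH=\cH(F_\nu D_\la D_\mu)$ on $\Bun_G\times Z^2$. Its fiber at $(0,0)$ is $\pi_{\nu+\la+\mu}$, which is extended by zero from a basic stratum. Over $Z'$ we have maps
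\[
\mathrm{pr}^*\pi_{\nu+\la+\mu}\longrightarrow\cH\longrightarrow T_{V_\mu}\cH(F_\nu D_\la)\longrightarrow\mathrm{pr}^*T_{V_\la\otimes V_\mu}\pi_\nu.
\]
The first comes from Lemma \ref{l:sp}(c), the second from Lemma \ref{l:remove}, and the third from the extension of $a_\la$ over $Z$. By Lemma \ref{l:sp}(a) the composite is pulled back from $\Bun_G$. Its restriction to $0\times\eta$ is $c_\la c_\mu$. Restricting to the diagonal $\Delta\cong Z$ instead, we find that
\begin{equation}\label{e:diag}
c_\la c_\mu\doteq\operatorname{sp}(a_{\la,\mu}).
\end{equation}
Here $a_{\la,\mu}$ is the map on the generic fiber of $\cH|_\Delta$ which is induced by $\cJ_\la*\cJ_\mu\to\cS_\la*\cS_\mu$.

In case (ii), the open immersion of Lemma \ref{l:local}(b) gives a map $\cH(F_\nu D_{\la+\mu})\to\cH|_\Delta$ which is an isomorphism over $0$. Over $\eta$, its composite with $a_{\la,\mu}$ is induced by a nonzero map $\cJ_{\la+\mu}\to\cS_\la*\cS_\mu$. This map factors through $\cS_{\la+\mu}$, because the other summands vanish on the open cell. Now (ii) follows from \eqref{e:diag}.

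In case (iii) we have $\mu=-\la$. Over $\Delta$, consider the closed substack on which the composite of the two moving modifications is an isomorphism. It is a bundle over $\Sht(F_\nu)\times Z$ whose fiber is the space of Lemma \ref{l:local}(a), and $\cL$ is pulled back from the base. The dualizing complex of the fiber is equivariant, with connected stabilizers, so it is the constant sheaf shifted by $2d_\la$. Restriction followed by the trace map therefore gives
\[
e\colon\cH|_\Delta\to\mathrm{pr}^*\pi_\nu.
\]

Over $0$, the map $e$ is induced by a map
\[
\cI(\sg y,\varpi^\la,\sg y)*\cI(\sg y,\varpi^{-\la},\sg y)\to\cI_{\sg y,\sg y}
\]
whose stalk at $1$ is the trace map of $\bA^{d_\la}$. By Proposition \ref{p:conv}(a) this is an isomorphism. Hence $\operatorname{sp}(e|_\eta)\doteq\operatorname{id}$.

Over $\eta$, recall from \cite[Prop.~VI.8.2]{FS} that the contraction $\cS_\la*\cS_{-\la}\to\cS_0$ is given by restricting to the fiber over $1$ and applying the Verdier duality pairing. On $\cJ_\la*\cJ_{-\la}$ this is the trace map of the open cell. So $e|_\eta\doteq\langle a_{\la,-\la}\rangle$, and (iii) follows from \eqref{e:diag}. \qed

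\section{Proof of Theorem A}\label{s:A}

By \S\ref{ss:coeff}, Theorem C holds in $D_{\rm lis}(\Bun_G,\ql)$, where we now work. The objects $\pi_\nu$ are compact. We use the spectral action \cite[Cor.~X.1.3]{FS}: perfect complexes on the stack of $L$-parameters act on compact objects, and the vector bundle attached to $V$, with its tautological action of $\cW_K$, acts as $T_V$. Functions on the stack act on an irreducible $\pi$ through their values at its semisimple parameter $\vp_\pi$.

Write $\vp=\vp_\te$, and let $N$ be the centralizer of $\vp(I_K)$ in $\Gh$. Non-singularity means that $N^\circ=\Th$, and then $N/\Th=\Omega$. For each $\la$ fix a nonzero vector $v_\la\in V_\la$ of weight $\la$.

\subsection{The parameter on inertia}\label{ss:inertia}
Let $\pi$ be an irreducible summand of $\pi_\nu$. Choose generators $\la_1,\dots,\la_m$ of $\bX$ which lie in one closed chamber and have regular sum $\rho$. Then $V_\rho\subset\bigotimes V_{\la_i}$. Let $E\subset V_\rho$ be the space of vectors on which $I_K^m$, acting on the tensor product through $\vp_\pi$, acts by the character $\boxtimes_i(\la_i\circ\vp)$. Put
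\[
E_n=V_{n\rho}\cap E^{\otimes n}\subset V_\rho^{\otimes n}.
\]
This is dual to the degree $n$ part of the quotient of $\bigoplus_nV_{n\rho}^*$ by the ideal generated by $E^\perp$. That graded ring defines the subscheme $\Gh/\Bh\cap\mathbb P(E)$ of $\mathbb P(V_\rho)$.

\begin{lem}\label{l:En}
$E_n\neq0$ for all $n\geq1$.
\end{lem}

\begin{proof}
Let $c\colon\pi_{\nu+n\rho}\to T_{V_{n\rho}}\pi$ be the projection of $c_{n\rho}$. It is nonzero by Theorem C(iii).

Choose a finite subset of $I_K$ which surjects onto the image of $(\vp_\pi,\vp)$. For each $\gamma$ in it and each of the $mn$ tensor factors $V_{\la_i}$, apply $\gamma-\la_i(\vp(\gamma))$ to that factor. This defines a map $b$ of vector bundles on the stack of parameters, from $V_{n\rho}$ to a sum of copies of $(\bigotimes V_{\la_i})^{\otimes n}$. By Theorem C(ii) we have $c_{n\rho}\doteq(c_{\la_1}\cdots c_{\la_m})^n$. So $b\circ c=0$ by Theorem C(i).

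If $E_n=0$, then $b$ is injective at $\vp_\pi$. The orbit of $\vp_\pi$ is closed and $\Gh$ is reductive, so there is a map $b'$ in the other direction with $b'b=1$ at $\vp_\pi$. By the Cayley-Hamilton theorem, $b'b$ acts unipotently on $T_{V_{n\rho}}\pi$. Hence $c=0$, a contradiction.
\end{proof}

It follows that $E$ contains $gv_\rho=\bigotimes gv_{\la_i}$ for some $g\in\Gh$. So $g^{-1}\vp_\pi g$ maps $I_K$ into $\Bh$, and its projection to $\Th$ is $\vp|_{I_K}$. As the image is finite, $\vp_\pi|_{I_K}$ is conjugate to $\vp|_{I_K}$.

\subsection{Passing to the group $N$}
Describe parameters as Weil-Deligne parameters \cite[Prop.~VIII.2.5]{FS}. Those whose restriction to $I_K$ is conjugate to $\vp|_{I_K}$ form an open and closed substack $\cC$. Their monodromy operator lies in $\operatorname{Lie}\Th$, on which Frobenius acts with finite order, so it vanishes. Therefore
\[
\cC=[N\vp(\Fr)/N].
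\]
By \S\ref{ss:inertia}, all the $\pi_\nu$ are supported on $\cC$.

Let $\mathcal R$ be the pushforward of the structure sheaf along $N\vp(\Fr)\to\cC$. For compact objects $A,A'$ supported on $\cC$, put $M(A,A')=\Hom(A,\mathcal R*A')$. These spaces are algebraic representations of $N$ and modules over $\cO(N\vp(\Fr))$. They have a composition law which is equivariant and bilinear over this ring, and
\[
\Hom(T_VA,T_{V'}A')=\bigl(M(A,A')\otimes\Hom(V,V')\bigr)^N.
\]
On $M(A,A')\otimes V$, the group $I_K$ acts through $\vp$ on $V$, and $\Fr$ acts through the tautological point $\mathbf u$ of $N\vp(\Fr)$. We write $M$ for any of these spaces, so that $c_\la\in(M\otimes V_\la)^N$. Let $c_\la[\la']$ be the component of $c_\la$ in the weight space $\la'$ of $V_\la$.

\begin{lem}\label{l:extremal}
$c_\la[\la']=0$ unless $\la'\in\Omega\la$.
\end{lem}

\begin{proof}
Use the notation of \S\ref{ss:inertia}, with $\la_1=\la$ and with $\vp$ in place of $\vp_\pi$. Since $N^\circ=\Th$, the fixed scheme of $\vp(I_K)$ on $\Gh/\Bh$ consists of the reduced points $w\Bh$ with $w\in W$. So $\Gh/\Bh\cap\mathbb P(E)$ consists of the reduced points with $w\in\Omega$. For large $n$, the space $E_n$ is therefore spanned by the vectors $(\bigotimes\dot wv_{\la_i})^{\otimes n}$ with $w\in\Omega$.

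By Theorem C(i) and (ii), the product $(c_{\la_1}\cdots c_{\la_m})^n$ lies in $M\otimes E_n$. By Theorem C(iii) we can remove all its factors but the first, by multiplying on the right by the $c_{-\la_i}$ and contracting. This does not affect the first tensor factor.
\end{proof}

Combining the lemma with Theorem C(ii), we get the following rule. If $\mu_1,\dots,\mu_j$ lie in one closed chamber, then
\begin{equation}\label{e:rule}
c_{\mu_1}[\mu_1']\cdots c_{\mu_j}[\mu_j']=0\quad\text{unless some $w\in\Omega$ has $\mu'_i=w\mu_i$ for all $i$.}
\end{equation}

\subsection{Idempotents}

\begin{prop}\label{p:idem}
For each $\nu$ there are orthogonal idempotents $e_w\in M(\pi_\nu,\pi_\nu)$, indexed by $w\in\Omega$, with $\sum e_w=1$ and $e_w=\dot w(e_1)$. For every $\la$ we have
\[
c_\la=\sum_{w\in\Omega}\dot w(g_\la\otimes v_\la),
\]
where $g_\la\in e_1M(\pi_{\nu+\la},\pi_\nu)e_1$ has weight $-\la$, and $g_\la g_{-\la}\doteq e_1$.
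\end{prop}

\begin{proof}
For $\la'\in\Omega\la$ put $e(\la,\la')=\langle c_\la[\la']\,c_{-\la}[-\la']\rangle\in M(\pi_\nu,\pi_\nu)$. By Theorem C(iii) we can scale the contraction so that $\sum_{\la'}e(\la,\la')=1$.

Let $\fc$ be an open Weyl chamber, let $\mu\in\fc$, and let $\la$ lie in the closure of $\fc$. By \eqref{e:rule}, the product $e(\la,\la')\,e(-\mu,-w\mu)$ vanishes unless $\la'=w\la$. Multiplying the two decompositions of $1$, we obtain
\begin{equation}\label{e:partition}
e(\la,\la')=\sum_{w\in\Omega,\ w\la=\la'}e(-\mu,-w\mu).
\end{equation}
Taking $\la\in\fc$ shows that $e^\fc_w=e(\la,w\la)$ depends only on $\fc$ and $w$, that these elements are orthogonal idempotents, and that $e_w^\fc=e_w^{-\fc}$.

We claim that they do not depend on $\fc$. Let $\fc'=s\fc$ be adjacent to $\fc$, and apply \eqref{e:partition} to a general $\la$ in the common wall. We see that $e^\fc_we^{\fc'}_{w'}=0$ unless $w'\in\{w,ws\}$, in which case $w\fc$ and $w'\fc'$ are adjacent or equal. For arbitrary $\fc$ and $\fc'$, insert the decompositions of $1$ along a minimal gallery. This gives
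\[
e^\fc_we^{\fc'}_{w'}\neq0\ \Longrightarrow\ \dist(w\fc,w'\fc')\leq\dist(\fc,\fc').
\]
The same statement for $-\fc'$ gives the opposite inequality. For adjacent chambers this excludes $w'=ws$. Hence $e^\fc_w=e^{\fc'}_w$, which proves the claim. Call this element $e_w$. We have $e_w=\dot w(e_1)$ because the $c_\la$ are $N$-invariant.

Finally, let $\la$ and $\mu$ be as before. Write $e_w=e(-\mu,-w\mu)$ and $e_{w'}=e(\mu,w'\mu)$. Then $e_w\,c_\la[\la']\,e_{w'}$ contains the factor $c_\mu[w\mu]\,c_\la[\la']\,c_\mu[w'\mu]$. By \eqref{e:rule} it vanishes unless $w=w'$ and $\la'=w\la$. This gives the formula for $c_\la$, with $g_\la\otimes v_\la=e_1c_\la$. Multiplying Theorem C(iii) by $e_1$ gives $g_\la g_{-\la}\doteq e_1$.
\end{proof}

The last relation holds for all $\nu$ and $\la$. So $g_\la$ is an isomorphism between the images of $e_1$ in $\pi_{\nu+\la}$ and in $\pi_\nu$.

\begin{lem}\label{l:decomp}
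Let $V$ be a representation of $\Gh$ with a basis of vectors $v_i$ of weights $\mu_i$. For each $i$ let $\nu_i\in\bX$, and let $h_i\in e_1M(\pi_{\nu_i},\pi_\nu)e_1$ be an isomorphism of weight $-\mu_i$ between the images of $e_1$. Then the maps
\[
a_i=\sum_{w\in\Omega}\dot w(h_i\otimes v_i)\colon\pi_{\nu_i}\to T_V\pi_\nu
\]
define an isomorphism $\bigoplus_i\pi_{\nu_i}\cong T_V\pi_\nu$.
\end{lem}

\begin{proof}
Let $v_i^*$ be the dual basis, and put $b_i=\sum_w\dot w(h_i^{-1}\otimes v_i^*)$. Both $a_i$ and $b_i$ are $N$-invariant. In a product of the two, the terms with $w\neq w'$ vanish because $e_we_{w'}=0$. So $b_ia_j=\delta_{ij}\sum_we_w=\delta_{ij}$, and $\sum_ia_ib_i=\sum_we_w\otimes\operatorname{id}_V=1$.
\end{proof}

Take $\nu=0$, $V=V_\mu$ and $h_i=g_{\mu_i}$. By Proposition \ref{p:idem}, the maps $a_i$ belonging to the extremal weights $\la\in W\mu$ are the $c_\la$. If $\mu$ is minuscule, there are no other weights. This proves Theorem A(c).

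\subsection{Frobenius}
Let $\la$ be as in Theorem C(iv). Multiplying that relation on the left by $e_1$ gives
\[
\mathbf u\cdot(g_\la\otimes v_\la)\in M\otimes v_{\sg\la}.
\]
On the component $\dot w\Th\vp(\Fr)$ of $N\vp(\Fr)$, the element $\mathbf u$ sends $v_\la$ to a unit times a vector of weight $w\sg\la$. As $\la$ is regular, $g_\la$ is supported on the component with $w=1$, and hence so is $e_1$. On this component write $\mathbf u=\mathbf t\,\vp(\Fr)$ with $\mathbf t\in\Th$.

An element $\beta\in\Gamma$ is a central cocharacter of $G$ over $K$, and so a character of ${}^LG$. Let $\pi$ be an irreducible summand of $\pi_\nu$. The character of $K^\times$ given by $\beta\circ\vp_\pi$ is the pullback along $\beta$ of the central character of $\pi$ \cite[Thm.~I.9.6]{FS}. It agrees with the one given by $\beta\circ\vp$ at $\varpi$, by the definition of $\pi_\nu$, and on units, by \S\ref{ss:inertia}. Hence
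\begin{equation}\label{e:central}
\beta(\mathbf t)\,e_1=e_1\qquad\text{for all }\beta\in\Gamma.
\end{equation}

The equations $\beta=1$ for $\beta\in\Gamma$ define the subtorus $(1-\sg)\Th$. Its translate by $\vp(\Fr)$ is the $\Th$-conjugacy class of $\vp(\Fr)$. So every function on $\cC$ acts on $e_1$ by its value at $\vp$. By $N$-invariance it acts in the same way on each $e_w$, and hence on $\pi_\nu$. This proves Theorem A(a).

For each $\chi\in\bX_\sg$ choose a representative $\la_\chi\in\bX$. Write $\la\in\chi$ as $\la_\chi+(\sg-1)\beta$ with $\beta\in\bX$, and put
\[
h_\la=(\sg\beta)(\mathbf t)\,g_{\la_\chi}\in e_1M(\pi_{\nu+\la_\chi},\pi_\nu)e_1.
\]
By \eqref{e:central} this does not depend on the choice of $\beta$. The function $(\sg\beta)(\mathbf t)$ is a unit of weight $(1-\sg)\beta$, so $h_\la$ is an isomorphism of weight $-\la$. Since $\sg\la=\la_\chi+(\sg-1)(\beta+\la)$, we have $h_{\sg\la}=(\sg\la)(\mathbf t)\,h_\la$.

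Let $V$ be a representation of ${}^LG$. For $v\in V$ of weight $\la$ put $a(v)=\sum_w\dot w(h_\la\otimes v)$. By Lemma \ref{l:decomp}, this defines an isomorphism
\[
a\colon\bigoplus_{\chi\in\bX_\sg}\pi_{\nu+\la_\chi}\boxtimes V[\chi]\longrightarrow T_V\pi_\nu.
\]
It is $I_K$-equivariant because $N$ commutes with $\vp(I_K)$. Moreover
\[
\mathbf u\cdot(h_\la\otimes v)=(\sg\la)(\mathbf t)\,h_\la\otimes\vp(\Fr)v=h_{\sg\la}\otimes\vp(\Fr)v,
\]
and the action of $\mathbf u$ commutes with that of $N$. So $\Fr\circ\,a(v)=a(\vp(\Fr)v)$. Both sides of the isomorphism are sheaves in degree zero, so it is $\cW_K$-equivariant. This proves Theorem A(b). \qed

\end{document}
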